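# Asymptotic enumeration of maps and triangulations on all surfaces, uniformly in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find asymptotic equivalents for the numbers of rooted maps and rooted triangulations, on orientable and non-orientable surfaces, when the size and the genus tend to infinity in an arbitrary way. The best previous estimate for genus proportional to size had an undetermined factor $e^{o(n)}$ and concerned orientable surfaces only. We also obtain the large-order behaviour of the genus expansion of the corresponding matrix models at every positive subcritical coupling. As a corollary we prove the conjecture of Garoufalidis and Mariño that the Stokes constant of non-orientable map enumeration is $i\sqrt6$.

## 1. Results

Maps may have loops and multiple edges, and are rooted at a flag. We treat two families:

- **(M)** rooted maps with $n$ edges;
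- **(T)** rooted triangulations with $2n$ faces.

Let $A_k(n)$ be the number of members of the family on a closed surface of Euler characteristic $2-k$, and write $k=2g$. Put $b=1$ if the surface is orientable (so $k$ is even) and $b=\frac12$ if it is not. Set
$$v=n+2-k,\qquad G_k(t)=\sum_n A_k(n)t^n .$$
Thus $v$ counts vertices and faces in (M), and vertices in (T).

### Previous results

For fixed $g$, Bender and Canfield [BC] proved in case (M) that $A_{2g}(n)$ is asymptotic to $t_g\,n^{5(g-1)/2}12^n$ (orientable) or $p_g\,n^{5(g-1)/2}12^n$ (non-orientable). Gao [Ga] treated (T). The growth of $t_g$ follows from Painlevé I [GLM, Ka]. Garoufalidis and Mariño [GM] conjectured that $p_g$ is governed by a Riccati equation (their Conjecture 1) with Stokes constant $i\sqrt6$ (their Conjecture 2). Carrell [Ca] proved the first conjecture, leaving the constant undetermined.

When $g$ grows with $n$, the best result is due to Budzinski and Louf [BL]. For orientable triangulations with $g/n\to\theta$ they proved
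$$A_{2g}(n)=n^{2g}\exp\big(f(\theta)n+o(n)\big)$$
with an explicit $f$. True equivalents in all regimes are known for orientable one-face maps, which satisfy a linear recurrence [EFLW]. See [LT] for a recent account of the state of the problem. For the non-orientable versions of (M) and (T), I know of no earlier determination of even the exponential order.

### New results

Define constants, and functions of $x\in(0,x_c)$, as follows.

| | (M) | (T) |
|---|---|---|
| $x_c,\ c,\ d,\ \gamma$ | $\frac13,\ 2,\ 2,\ \frac12$ | $\frac14,\ 6,\ 1,\ \frac23$ |
| $t$ | $x(1+3x)^{-2}$ | $x(1+8x)^{-3/2}$ |
| $\Delta$ | $\sqrt{(1-3x)(1+x)}$ | $\sqrt{1-4x}$ |
| $\eta$ | $(1+3x)\Delta/(2x)$ | $(1+8x)\Delta/(6x)$ |
| $\ell$ | $2\log\frac{1-x+\Delta}{2x}$ | $\log\frac{1+\Delta}{1-\Delta}$ |
| $R$, orientable | $\dfrac{\sqrt x\,(1+3x)}{(1-3x)^{3/4}(1+x)^{1/4}}$ | $\dfrac{1+8x}{(1-4x)^{3/4}}$ |
| $R$, non-orientable | $c\eta e^{-\ell/2}$ | $c\eta e^{-\ell/2}$ |

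The function $t$ increases from $0$ to $t_c=1/12$, respectively $1/(12\sqrt3)$. Put $\zeta=\eta-\ell$. Differentiation gives
$$\partial_x\zeta=-\frac{(1-x/x_c)\Delta}{cx^2},\qquad \partial_x\ell=-\frac{d}{x\Delta},\qquad t\partial_t\zeta=-\eta. \tag{1.1}$$
So $\partial\zeta/\partial\ell$ increases strictly with $\ell$, and $\zeta=\ell=0$ at $x_c$. It follows that $\eta/\zeta=1+\ell/\zeta$ increases from $1$ to $\infty$ on $(0,t_c)$, and that
$$W:=t\partial_t(\eta/\zeta)>0 .$$
Finally, let
$$\alpha=k-b-\tfrac12,\qquad K=\frac{2\,\Gamma(1+b)}{(2\pi)^{3/2}},\qquad \Gamma^*(z)=\frac{\Gamma(z)}{\sqrt{2\pi}\,z^{z-1/2}e^{-z}} .$$

**Theorem 1.** The following hold for both families, on orientable and non-orientable surfaces.

(i) Let $k\to\infty$ and $v\to\infty$, with no relation between them. Then
$$\boxed{\;A_k(n)\sim \frac{K}{\Gamma^*(k/\zeta)^{d}}\;\frac{R\,\Gamma(\alpha)}{\sqrt{2\pi kW}}\;(b\zeta)^{-\alpha}\,t^{-n}\;}$$
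where all functions are evaluated at the unique point with $\eta/\zeta=n/k$.

(ii) Let $k\to\infty$ with $v\ge d$ fixed. Then
$$A_k(n)\sim K\,(2\pi ck)^{d/2}\,(c/b)^{\alpha}\,\Gamma(\alpha)\,\frac{(cd\,k\log k)^{v-d}}{(v-d)!}.$$

Every member of the family has $v\ge d$. So Theorem 1 and the fixed-genus theorems cover all regimes.

For example, when $g/n$ stays in a compact subset of $(0,\frac12)$, the orientable count is asymptotic to $n^{2g-5/2}e^{nf(g/n)}$ times an explicit function of $g/n$. Here $f(\theta)=2\theta\log\frac{2\theta}{e\zeta}-\log t$. The non-orientable count is larger by a factor of order $4^g\sqrt g$.

**Theorem 2.** For every $t_0\in(0,t_c)$, uniformly in $t\in[t_0,t_c)$,
$$G_k(t)\sim K\,R(t)\,\Gamma(\alpha)\,(b\zeta(t))^{-\alpha}\qquad(k\to\infty).$$

Up to a constant factor, $G_k$ is $t\partial_t$ of a genus-$g$ free energy of the quartic Wishart model or the cubic matrix model. Theorem 2 is thus a one-instanton large-order formula of the kind predicted in [Da, MSW].

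**Corollary 3.** As $g\to\infty$ through $\frac12\mathbb N$,
$$p_g\sim\frac{2\sqrt3}{\pi}\,\frac{\Gamma(2g-1)}{\Gamma\big(\frac{5g-3}{2}\big)}\Big(\frac{5}{4\sqrt6}\Big)^{2g-1}.$$
Hence Conjecture 2 of [GM] holds: $S'=i\sqrt6$.

The non-orientable results rest on a new exact recurrence. For $n\geq1$, let $a_n(N)$ be the sum of $N^v$ over the orientable members of size $n$. Let $m_n(N)$ be the same sum over all members, orientable or not. Put $a_0=N^2$, and $m_0=N^2$ in (M), $m_0=N^2+N$ in (T).

**Theorem 4.** The polynomials $e_n(N)=m_n(N+1)-a_n(N)$ satisfy
$$e_{n+1}=c(n+\gamma)\,(2e_n+3a_n)+\sum_{i+j=n}e_ie_j\qquad(n\ge0).$$

Here $c(n+\gamma)$ is $2n+1$ in (M) and $6n+4$ in (T). This is a finite-size form of the Riccati equation of [BN, GM], and a quadratic recurrence of the kind requested in [GM, Problem 2]. Considerably longer recurrences were derived from the BKP hierarchy in [Ca, BCD].

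**Method.** We write $G_k$ as a Laplace transform in the variable $\zeta$ and show that the normalized Laplace densities converge to a holomorphic function $Y$ (Sections 3–5). The saddle-point method then gives Theorem 1 with $Y$ unknown (Section 6). Comparison with matrix integrals of fixed size determines $Y$ on an arithmetic progression, and hence everywhere (Section 7).

Below, $C$ and $c_0$ denote positive constants that may change from line to line.

## 2. Proof of Theorem 4

For an integer $N\ge1$, let $\langle\cdot\rangle$ be the normalized integral against $\prod_{i<j}|x_i-x_j|^{2b}\prod_{i=1}^N w_b(x_i)\,dx_i$, where

- in (M), $w_b(x)=x^{b-1}e^{-b(x-tx^2/2)}$ on $(0,\infty)$;
- in (T), $w_b(x)=e^{-b(x^2/2-\lambda x^3/3)}$ on $\mathbb R$, with $\lambda^2=t$.

We take $t\le0$ small, so that the integrals converge and the total mass is nonzero. Let $Z(t)$ be the total mass divided by its value at $t=0$. The standard Wick expansion [LZ, GJ1] gives the Taylor series
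$$\log Z=\sum_{n\ge1}\frac{b}{cn}F_n(N)t^n,\qquad F_n=a_n\ \ (b=1),\qquad F_n=m_n\ \ (b=\tfrac12). \tag{2.1}$$
In (M) the diagrams are bipartite quadrangulations with $n$ faces, which correspond to maps with $n$ edges by Tutte's bijection.

Write $P_j=\sum x_i^j$, $F=\sum_{n\ge0}F_nt^n$ and $\dot F=\sum_{n\ge0} c(n+\gamma)F_nt^n$. Dilate the variables, and in (T) also translate them, in the integrals of $1$ and of $P_1$. This gives, as Taylor series,
$$\begin{aligned}\text{(M):}\quad&\langle P_1\rangle=F,&&\langle P_2\rangle=(F-F_0)/t,&&\operatorname{Var}P_1=\dot F/b,\\ \text{(T):}\quad&\langle P_1\rangle=\lambda F,&&\langle P_2\rangle=F,&&\operatorname{Var}P_1=(N+t\dot F)/b.\end{aligned}\tag{2.2}$$

**Lemma 5.** Let $N$ be odd. Let $x_1,\dots,x_{N+1}$ follow the ensemble with $b=\frac12$, and let $y_1,\dots,y_N$ independently follow the ensemble with $b=1$. Then
$$\big\langle (P_1(x)-P_1(y))^2\big\rangle=\big\langle P_2(x)-P_2(y)\big\rangle .$$

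*Proof.* Put $w=w_{1/2}$, $S(z)=\langle\prod(z-x_i)\rangle$, and
$$[f,h]=\iint \operatorname{sgn}(z-z')f(z)h(z')w(z)w(z')\,dz\,dz' .$$
We recall the skew-orthogonality of $S$ [Ey]. By de Bruijn's formula, $S(z)$ is proportional to the Pfaffian of the matrix $([x^i,x^j])_{0\le i,j\le N+1}$ bordered by the vector $(z^i)$. So $[S,h]$ is proportional to the Gram Pfaffian of $1,x,\dots,x^{N+1},h$. It therefore vanishes when $\deg h\le N+1$.

We have $w_1=\phi w^2$, with $\phi=x$ in (M) and $\phi=1$ in (T). If $f$ is a polynomial, then $h=\partial_x(\phi fw)/w$ is a polynomial of degree at most $\deg f+2$. Also $\phi fw$ vanishes at both ends of the interval. Hence
$$2\int Sf\,w_1=[S,h]=0\qquad(\deg f\le N-1).\tag{2.3}$$

The coefficient of $z^{-1}$ at infinity in $S(z)/\prod(z-y_j)$ is $\sum_jS(y_j)/\prod_{i\ne j}(y_j-y_i)$. Multiply the $j$th term by the squared Vandermonde determinant. The result is $S(y_j)$ times a polynomial of degree $N-1$ in $y_j$. By (2.3), this coefficient has mean zero.

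On the other hand, the coefficient of $z^{-1}$ in $\prod(z-x_i)/\prod(z-y_j)$ is $\frac12\big((P_1(x)-P_1(y))^2-P_2(x)+P_2(y)\big)$. ∎

Insert (2.2) in Lemma 5. In both families this gives
$$e_{n+1}=\sum_{i+j=n}e_ie_j+c(n+\gamma)\big(2m_n(N+1)+a_n(N)\big)$$
for odd $N$, and hence as an identity of polynomials. This proves Theorem 4. ∎

## 3. Differential equations

The recurrences of Carrell–Chapuy [CC] and Goulden–Jackson [GJ2] state that, for $n\ge1$,
$$\text{(M):}\quad(n+1)a_n=4N(2n-1)a_{n-1}+(n-1)(2n-1)(2n-3)a_{n-2}+3\sum(2i+1)(2j+1)a_ia_j,$$
$$\text{(T):}\quad(n+1)a_n=4N(3n-1)a_{n-1}+4n(3n-2)(3n-4)a_{n-2}+4\sum(3i+2)(3j+2)a_ia_j .$$
The sums run over $i,j\ge0$ with $i+j=n-2$. We set $a_{-1}=0$ in (M) and $a_{-1}=-N/2$ in (T). We also set $e_{-1}=-\frac12$.

Planar maps cancel in the top coefficient of $e_n$, so $\deg e_n\le n+1$. For $\epsilon\in\{0,1\}$ define
$$\sigma^\epsilon=\sum_{n\ge-1}\hbar^{n+2}a_n(\hbar^{-1}-\epsilon)\,t^{n+\gamma},\qquad \beta=\sum_{n\ge-1}\hbar^{n+1}e_n(\hbar^{-1}-1)\,t^{n+\gamma}.$$
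A subscript $k$ on a series in $\hbar$ denotes the coefficient of $\hbar^k$. Each $\sigma^\epsilon_k$ and $\beta_k$ converges for small $t$, because fixed-genus counts grow at most exponentially. For $k\ge2$,
$$t^\gamma G_k=\sigma^0_k\ \ \text{(orientable)},\qquad t^\gamma G_k=\beta_{k-1}+\sigma_k^1-\sigma_k^0\ \ \text{(non-orientable)}.\tag{3.1}$$

Introduce

- in (M): $s=t^{-1/2}$, $Q=s^2-8(1-\epsilon\hbar)$, $q=2(1-\epsilon\hbar)^2$;
- in (T): $s=t^{-2/3}/4$, $Q=4s$, $q=0$.

A prime on a function denotes $\partial_s=-ct^{1+\gamma}\partial_t$. Write $\sigma=\sigma^\epsilon$ and $u=-\sigma'$. Comparing coefficients, the two recurrences above and Theorem 4 become
$$\hbar^2u''+6u^2=Qu+\tfrac12Q'\sigma-q,\tag{3.2}$$
$$4\beta^2-8\hbar\beta'=Q-12u\qquad(\epsilon=1).\tag{3.3}$$

At order $\hbar^0$, (3.2) determines the series $\sigma_0$ from its leading term. Substitution verifies that the solution is
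$$\text{(M): }\ \sigma_0=\sqrt x(1-x),\ \ u_0=x;\qquad \text{(T): }\ \sigma_0=-\frac{1+2x}{2x^{1/3}},\ \ u_0=x^{1/3}.$$
Put
$$J=\zeta'=ct^\gamma\eta,\qquad D=\partial_\zeta=J^{-1}\partial_s .$$
Then $J=\Delta x^{\gamma-1}$ and $Q_0-12u_0=J^2$.

Modulo $\hbar^2$, passing from $\epsilon=0$ to $\epsilon=1$ changes $Q-12u$ from $J(t)^2$ to $(1-\hbar)^{2-2\gamma}J((1-\hbar)t)^2$. By (1.1), $\eta+t\partial_t\eta=t\partial_t\ell=-\eta D\ell$. Therefore
$$Q_1-12u_1=2\epsilon J^2D\ell.\tag{3.4}$$
For $k\ge3$, the coefficient of $\hbar^k$ in (3.2) is
$$J^2\sigma_k'-\tfrac12Q'\sigma_k=\sigma_{k-2}'''-2\epsilon J^2(D\ell)\,\sigma_{k-1}'-6\sum_{\substack{i+j=k\\ i,j\ge2}}\sigma_i'\sigma_j'.\tag{3.5}$$
For $k=2$ the right side is instead $-u_0''-6u_1^2+Q_1u_1-q_2$.

The left side of (3.5) equals $J^3\mu\,D(\sigma_k/\mu)$, where $\mu'/\mu=Q'/(2J^2)$. Explicitly, $\mu=x^{-1/2}(1+x)^{-1}$ in (M) and $\mu=x^{-1/3}$ in (T). Put $\rho=(\mu J^3)^{-1/2}$. The table gives
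$$t^\gamma R=\rho\ \ \text{(orientable)},\qquad t^\gamma R=Je^{-\ell/2}\ \ \text{(non-orientable)}.\tag{3.6}$$

We normalize the unknowns by
$$f_k=\sigma_k/J,\qquad U_k=\sigma_k'/J^2=(D+D\log J)f_k,\qquad \psi_k=2^{-k}\beta_k/J .$$
Equations (3.3) and (3.4) give $\beta_0=-J/2$ and, for $k\ge2$,
$$2\psi_1=D\log(Je^{-\ell/2}),\qquad \psi_k=-(D+D\log J)\psi_{k-1}+\sum_{\substack{i+j=k\\ i,j\ge1}}\psi_i\psi_j-3\cdot2^{-k}U_k ,\tag{3.7}$$
where $U_k$ is taken with $\epsilon=1$.

## 4. Continuation in $\zeta$

Let $\Sigma$ be the sector $|\arg\zeta|<3\pi/2$ on the Riemann surface of the logarithm.

**Lemma 6.** The inverse function $x(\zeta)$ extends holomorphically from $(0,\infty)$ to $\Sigma$, omitting $0$ and the zeros of $\Delta^2$. On closed subsectors, $x_c-x\sim C\zeta^{2/5}$ as $\zeta\to0$, and $x\sim1/(c\zeta)$ as $\zeta\to\infty$.

*Proof.* By (1.1), $\zeta^{2/5}$ is a local coordinate at $x_c$. Near $x=0$, $\zeta$ equals $1/(cx)+d\log x$ plus a holomorphic function. Local inversion gives the continuation and the stated behaviour for small and for large $|\zeta|$.

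By symmetry it suffices to consider $\arg\zeta\le0$. Suppose that the maximal sector of continuation $-\varphi<\arg\zeta\le0$ has $\varphi<3\pi/2$. By compactness $\varphi>0$, and continuation outward along the ray $\arg\zeta=-\varphi$ stops at a finite point $\zeta_0$.

In the metric $|\partial_x\zeta|\,|dx|$, the points $x=0$ and $x=\infty$ are at infinite distance. So $x(\zeta)$ has a finite nonzero limit at $\zeta_0$, which must be a zero of $\Delta^2$. At such a point $\eta=0$ and $e^\ell=1$. Hence $\zeta_0\in2\pi i\mathbb Z$, and $\varphi=\pi/2$.

On this ray $x(\zeta)$ starts in the upper half-plane. Let $x_1$ be the first real point it reaches, possibly as a limit. By (1.1), the upper half-plane branch of $\zeta(x)$ satisfies $\zeta\ge0$ on $(0,x_c]$ and $\operatorname{Im}\zeta\ge d\pi$ on $(-\infty,0)$. Thus $x_1>x_c$.

But this branch maps $(x_c,\infty)$ into the negative imaginary axis with nonzero derivative. By uniqueness of the local inverse, $x(\zeta)$ was already real before reaching $x_1$. This is a contradiction. ∎

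Let $\mathcal S_\nu$ be the space of holomorphic functions on $\Sigma$ that are $O(|\zeta|^{-\nu})$ on every closed subsector, both at $0$ and at $\infty$. Define $\mathcal S^+_\nu$ in the same way with the bound $O(|\zeta|^{-\nu}(1+|\zeta|))$. By Cauchy's estimate, $D$ raises $\nu$ by one.

By Lemma 6 the following functions are holomorphic and zero-free on $\Sigma$. Their moduli are comparable to the indicated powers of $|\zeta|$.

| | $J$ | $J/\mu$ | $J/\rho$ | $e^{\ell/2}$ |
|---|---|---|---|---|
| exponent at $0$ | $1/5$ | $1/5$ | $1/2$ | $0$ |
| exponent at $\infty$ | $1-\gamma$ | $0$ | $(d+1)/2$ | $d/2$ |

In particular, their logarithmic derivatives with respect to $\zeta$ lie in $\mathcal S_1$.

**Lemma 7.** We have $f_k\in\mathcal S_{k-1}$ and $U_k\in\mathcal S_k$ for $k\ge2$, and $\psi_k\in\mathcal S_k$ for $k\ge1$.

*Proof.* We claim that the right side of (3.5) lies in $J^4\mathcal S_k$. For $k=2,3$ this uses $u_0''\in J^4\mathcal S_2$ and $u_1\in J^2\mathcal S_1$, which follow from $12u_0=Q_0-J^2$ and (3.4). Indeed, in (M) constants lie in $J^2\mathcal S_1$, while in (T) the constants $Q''$, $Q_1$, $q_2$ vanish. All other terms are covered by induction.

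Thus $D(\sigma_k/\mu)\in(J/\mu)\mathcal S_k$. Also $\sigma_k/\mu\to0$ as $\zeta\to+\infty$, because $\sigma_k=O(t^\gamma)$. Integrating from infinity and using $k\ge2$ gives $\sigma_k/\mu\in(J/\mu)\mathcal S_{k-1}$. This proves the statements on $f_k$ and $U_k$. The statement on $\psi_k$ follows from (3.7). ∎

In particular $G_k$ continues analytically along $(0,t_c)$. By Pringsheim's theorem it converges for $|t|<t_c$.

## 5. The limit $k\to\infty$ in Laplace space

Let $f\in\mathcal S_\nu$ with $\nu>0$, or $f\in\mathcal S_\nu^+$ with $\nu>1$. Laplace inversion gives a holomorphic function $\hat f$ on $|\arg z|<\pi$ such that
$$f(\zeta)=\int_0^{e^{i\varphi}\infty}e^{-z\zeta}z^{\nu-1}\hat f(z)\,dz\qquad(|\varphi|<\pi,\ \ |\varphi+\arg\zeta|<\pi/2).$$
Indeed, $z^{\nu-1}\hat f(z)=\frac1{2\pi i}\int e^{z\zeta}f(\zeta)\,d\zeta$. The contour consists of an arc of radius $1/|z|$ and two rays with $|\arg(z\zeta)|$ slightly larger than $\pi/2$. This formula shows that, for each $\vartheta<\pi$, the respective norm
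$$\|f\|_\nu=\sup_{|\arg z|\le\vartheta}|\hat f(z)|,\qquad \|f\|^+_\nu=\sup_{|\arg z|\le\vartheta}\frac{|\hat f(z)|}{1+1/|z|}$$
is finite. These norms play the role of the factorially weighted norms of Betz and Teufel [BT].

Regarding $Df$ as an element of order $\nu+1$, we have $\widehat{Df}=-\hat f$. So **$D$ preserves the norms**. Products become convolutions, and therefore
$$\|fh\|_{\nu+\nu'}\le \mathrm B(\nu,\nu')\|f\|_\nu\|h\|_{\nu'},\qquad \|fh\|^+_{\nu+\nu'}\le \mathrm B(\nu,\nu'-1)\|f\|_\nu\|h\|^+_{\nu'},\tag{5.1}$$
where $\mathrm B$ is the beta function. In particular, multiplication by a fixed element of $\mathcal S_j$, $j\geq1$, has norm $O(\nu^{-j})$ on elements of large order $\nu$.

We need two more estimates. First,
$$\mathrm B(i,k-i-3)\le Ck^{-2}2^{-i}\qquad(2\le i\le k/2,\ k\ge12).\tag{5.2}$$
To see this, put $m=k-i-3$ and write $\mathrm B(i,m)=\frac1{m(m+1)}\prod_{j=2}^{i-1}\frac{j}{m+j}$. All but at most two factors of the product are at most $\frac12$.

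Second, for $\nu\ge2$,
$$\|e^{\ell/2}f\|_\nu^+\le C\nu^2\|f\|_\nu,\tag{5.3}$$
where the right side uses a slightly larger $\vartheta$. Since $e^{\ell/2}\zeta^{-2}\in\mathcal S_2^+$, (5.1) bounds $\|e^{\ell/2}\zeta^{-2}f\|^+_{\nu+2}$ by $C\|f\|_\nu$. Multiplication by $\zeta^2$ differentiates the Laplace density twice, with no boundary terms. Cauchy's estimate on discs of radius $c_0|z|/\nu$ then gives (5.3).

**Lemma 8.** For each $\vartheta<\pi$, the sequences $\|f_k\|_{k-1}$, $\|U_k\|_k$ and $\|\psi_k\|_k$ are $O(\lambda^k)$ for every $\lambda>1$.

*Proof.* Let $M_k=\|f_k\|_{k-1}$, so that $\|U_k\|_k\le CM_k$. For $k\geq4$, equation (3.5) divided by $J^4$ reads
$$\Big(D+D\log\frac J\mu\Big)f_k=D^3f_{k-2}+\sum_{j=1}^3L_jD^{3-j}f_{k-2}-2\epsilon(D\ell)U_{k-1}-6\sum_{\substack{i+j=k\\ i,j\ge2}} U_iU_j,$$
with fixed $L_j\in\mathcal S_j$. The left side has norm at least $(1-C/k)M_k$. By (5.1) and (5.2), for large $k$,
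$$M_k\le\Big(1+\frac Ck\Big)\max(M_{k-1},M_{k-2})+\frac C{k^2}\sum_{2\le i\le k/2}2^{-i}M_iM_{k-i}.\tag{5.4}$$
Induction gives $M_k\le A^k$ for a sufficiently large $A$. So $\Lambda=\limsup M_k^{1/k}$ is finite.

Suppose $\Lambda>1$, and choose $\lambda$ with $\max(1,2\Lambda/3)<\lambda<\Lambda$. Then $\sum(2\lambda)^{-i}M_i<\infty$, and (5.4) gives
$$\lambda^{-k}M_k\le\Big(\frac{1+C/k}{\lambda}+\frac{C}{k^2}\Big)\max_{j<k}\lambda^{-j}M_j .$$
So $\lambda^{-k}M_k$ is bounded, which contradicts $\lambda<\Lambda$. Hence $\Lambda\le1$.

By (3.7) and the bound just proved for $U_k$, the sequence $1+\|\psi_k\|_k$ also satisfies (5.4). The same argument applies to it. ∎

**Proposition 9.** In each of the four cases there are holomorphic functions $Y_k$ and $Y$ on $|\arg z|<\pi$ such that, for large $k$,
$$G_k=R\,b^{-\alpha}\int_0^{e^{i\varphi}\infty}e^{-z\zeta}z^{\alpha-1}Y_k(z)\,dz,$$
and, on every sector $|\arg z|\le\vartheta<\pi$,
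$$|Y(z)|+k\,|Y_k(z)-Y(z)|\le C\,(1+1/|z|).$$

*Proof.* The point is that division by $R$ removes all terms of relative size $1/k$ from the recurrences.

*Orientable case.* Here $\epsilon=0$ and $k$ is even. Put $h_k=\sigma_k/\rho=(J/\rho)f_k\in\mathcal S^+_{k-3/2}$, and let $L=D\log(\rho/\mu)\in\mathcal S_1$. Since $\rho/\mu=(J\rho)^3$, we have
$$J^{-3}\rho^{-1}(JD)^3(\rho h)=(D+L)D^2h+\tilde L_2Dh+\tilde L_3h$$
with fixed $\tilde L_j\in\mathcal S_j$. Dividing (3.5) by $J^3\rho$ therefore gives
$$(D+L)(h_k-D^2h_{k-2})=\tilde L_2Dh_{k-2}+\tilde L_3h_{k-2}-6\sum_{\substack{i+j=k\\ i,j\ge2}}U_{\min(i,j)}\,(D+D\log\rho)h_{\max(i,j)} .$$
For large $k$, the operator $D+L$ decreases the norm by a factor of at most $2$. Lemma 8 gives $\sum2^{-i}\|U_i\|_i<\infty$. So (5.1) and (5.2) yield
$$\|h_k-D^2h_{k-2}\|^+\le Ck^{-2}\max_{4\le j<k}\|h_j\|^+ ,$$
each function being measured at its own order.

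Since $\prod(1+Ck^{-2})$ converges, the norms $\|h_k\|^+$ are bounded. Hence $|\hat h_k-\hat h_{k-2}|\le Ck^{-2}(1+1/|z|)$. By (3.1) and (3.6), we may take $Y_k=\hat h_k$ and $Y=\lim\hat h_k$.

*Non-orientable case.* Put $h_k=e^{\ell/2}\psi_k\in\mathcal S^+_k$. Using the value of $\psi_1$, equation (3.7) becomes, for $k\geq3$,
$$h_k+Dh_{k-1}=\sum_{\substack{i+j=k\\ i,j\ge2}}\psi_{\min(i,j)}h_{\max(i,j)}-3\cdot2^{-k}e^{\ell/2}U_k .$$
The last term has exponentially small norm, by (5.3) and Lemma 8. Thus
$$\|h_k+Dh_{k-1}\|^+\le Ck^{-2}\Big(1+\max_{2\le j<k}\|h_j\|^+\Big).$$
As before, $\hat h_k$ converges to a limit $Y$ at the required rate. Finally, (3.1) and (3.6) give
$$G_k=R\,2^{k-1}\Big(h_{k-1}+2^{1-k}e^{\ell/2}(\sigma^1_k-\sigma^0_k)/J\Big).$$
The second term in the bracket is again exponentially small in $\|\cdot\|^+_{k-1}$. ∎

## 6. Coefficient extraction

Write $G_k=R\,\Gamma(\alpha)(b\zeta)^{-\alpha}\Theta_k$. For $|\arg\zeta|\le\vartheta<\pi$, Proposition 9 says that $\Theta_k$ is the mean of $Y_k(\xi/\zeta)$, where $\xi$ has the Gamma$(\alpha)$ distribution. Cauchy's estimate gives $|z\partial_zY|\le C(1+1/|z|)$. Since $\xi/k$ concentrates at $1$ on the scale $k^{-1/2}$,
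$$\Theta_k=Y(k/\zeta)+O\big(k^{-1/2}(1+|\zeta|/k)\big).\tag{6.1}$$
For $\vartheta\le|\arg\zeta|\le\vartheta+1$, integrating along a ray with $|\varphi|=\vartheta$ gives
$$|\Theta_k|\le C(1+|\zeta|/k)\cos(|\arg\zeta|-\vartheta)^{-\alpha}.\tag{6.2}$$

We use these estimates for complex $t$ near the interval $(0,t_c)$ and near its endpoints. They hold there by analytic continuation. The table in Section 1 gives the following local behaviour.

*Near $t_c$.* Put $\delta(t)=\log(t_c/t)$. Then $R$ is asymptotic to a constant times a power of $\delta(t)$, and
$$\log\zeta=\tfrac54\log\delta(t)+\big(\text{a real-analytic function of }\sqrt{\delta(t)}\big).\tag{6.3}$$

*Near $0$, with $|\arg t|\le\pi$.* Put $p=b+(d-3)/2$. With holomorphic error terms,
$$\zeta=\frac1{ct}+d(\log t-1)+O(t),\qquad R=t^p(1+O(t)).\tag{6.4}$$
Consequently $\chi=-\log(ct\zeta)$ satisfies
$$(t\partial_t)^m\chi=cd\,t\log(1/|t|)\,(1+o(1))\qquad(m=0,1,2,3).\tag{6.5}$$

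The remaining values of $t$ are controlled combinatorially.

**Lemma 10.** Let $\theta_0>0$ and $r_\infty\in(0,t_c]$. There are $r_1\in(0,r_\infty)$ and $C$ such that $|G_k(re^{i\theta})|\le CG_k(r_1)$ for all $k\ge2$, all $\theta_0\le|\theta|\le\pi$, and all $r<t_c$ close to $r_\infty$.

*Proof.* Up to a constant, $\sum A_k(n)t^n/n$ counts unrooted maps with weight $1/|\mathrm{Aut}|$. We claim that it equals $\Phi_k(\omega(t))$, where both series have nonnegative coefficients and $\omega$ does not depend on $k$.

In (M), delete vertices of degree one repeatedly. A map is recovered from the resulting core by placing a plane tree in every corner. So $\omega=t\,\mathrm{Cat}(t)^2$, where $\mathrm{Cat}$ is the Catalan series.

In (T), pass to the dual cubic map. Delete every planar part attached by a bridge, together with that bridge, and erase the resulting vertices of degree two. Since $k$ is additive over bridges and $k\ge2$, this yields a well-defined cubic core. The map is recovered by attaching a sequence of planar one-leg pieces along each core edge, each on either side. One attachment has generating function $P=\frac12+t^{1/3}\sigma_0$. So $\omega=t(1-2P)^{-3}=x(1+2x)^{-3}$.

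In both cases $\omega$ and $\partial_t\omega$ are bounded on $[0,t_c)$, and the coefficients of $t$ and $t^2$ in $\omega$ are positive. Hence $|\omega(re^{i\theta})|\le\omega(r)-c_0\le\omega(r_1)$ for a suitable $r_1$. Now use $G_k=(t\partial_t\omega)\,(\partial_\omega\Phi_k)(\omega)$. ∎

Let $r$ be the value of $t$ at which $\eta/\zeta=n/k$. Put
$$\kappa=\frac{k}{\zeta(r)},\qquad V=kW(r),\qquad \Omega=R(r)\Gamma(\alpha)(b\zeta(r))^{-\alpha}r^{-n}.$$

**Proposition 11.** Let $y(\kappa)$ denote either $1+1/\kappa$ or $\min(1,\kappa)^{d/2}$. Assume that $Y(z)=O(y(|z|))$ on every sector $|\arg z|\le\vartheta<\pi$. Then, as $k,v\to\infty$,
$$A_k(n)=\frac{\Omega}{\sqrt{2\pi V}}\big(Y(\kappa)+o(y(\kappa))\big).$$

*Proof.* Passing to subsequences, we may assume $r\to r_\infty\in[0,t_c]$. We have
$$A_k(n)=\frac{\Omega}{2\pi i}\oint I(t)\frac{dt}{t},\qquad I(t)=\frac{G_k(t)t^{-n}}{\Omega}.$$

*The saddle point.* If $r_\infty>0$, put $\delta=\delta(r)$. Then $V\asymp k\delta^{-2}$, and $(t\partial_t)^m\log\zeta=O(\delta^{-m})$ near $r$ for $m=1,2,3$.

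If $r_\infty=0$, the saddle equation reads $k\,r\partial_r\chi(r)=v-2=\kappa\ell(r)$. So (6.5) gives $V\sim k\chi(r)\sim v$. Moreover $\kappa\ge c_0/\log k$, since $\kappa\ell(r)\ge1$ and $\ell(r)\asymp\log(k/\kappa)$.

In both cases, put $t=re^{i\tau/\sqrt V}$ with $\tau$ fixed. Then $R(t)/R(r)\to1$ and $\zeta(t)/\zeta(r)\to1$. In the Taylor expansion of $-k\log\zeta-n\log t$, the linear term vanishes and the cubic remainder tends to zero. The error in (6.1) is $o(y(\kappa))$, and so is $Y(k/\zeta(t))-Y(\kappa)$, by Cauchy's estimate. Hence
$$I(t)=\big(Y(\kappa)+o(y(\kappa))\big)e^{-\tau^2/2}.$$
It remains to dominate the integrand.

*Case $r_\infty>0$.* Here $y(\kappa)\asymp1$. Integrate over $|t|=r$. For a small fixed $\theta_0$,
$$|\zeta(re^{i\theta})|\ge\zeta(r)\,(1+\theta^2/\delta^2)^{c_0}\qquad(|\theta|\le\theta_0).$$
If $r_\infty<t_c$, this follows from $W>0$. If $r_\infty=t_c$, use (6.3). The real part of its first term increases by $\frac58\log(1+\theta^2/\delta^2)$. That of its second term changes only by $O(\min(\theta^2\delta^{-3/2},|\theta|^{1/2}))$.

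On this arc $|\arg\zeta|\le3\pi/4$, so (6.1) gives $|I|\le C(1+\theta^2/\delta^2)^{C-c_0k}$. This justifies dominated convergence in $\tau$.

On the rest of the circle, Lemma 10 and (6.1) give
$$|I|\le C\big(\zeta(r)/\zeta(r_1)\big)^\alpha/R(r).$$
This is $o(V^{-1/2})$, because $\limsup\zeta(r)/\zeta(r_1)<1$ and $\zeta(r)\asymp\delta^{5/4}$.

*Case $r_\infty=0$.* Fix a small $r_0$. Use the contour made of

- the arc $|t|=r$, $|\arg t|\le3\pi/4$;
- the two segments $\arg t=\pm3\pi/4$, $r\le|t|\le r_0$;
- the arc $|t|=r_0$, $3\pi/4\le|\arg t|\le\pi$.

Put $w=t/r$. Since $\alpha+p-n=d/2-v$, (6.4) gives
$$I(t)=\Theta_k(t)\,w^{d/2-v}e^{\alpha(\chi(t)-\chi(r))}(1+O(|t|)).\tag{6.6}$$

On the inner arc, (6.5) with $m=2$ gives $\operatorname{Re}\chi(re^{i\theta})-\chi(r)\le-c_0\theta^2\chi(r)$. So $|I|\le Cy(\kappa)e^{-c_0V\theta^2}$ there.

On the other parts, (6.5) with $m=0$ gives
$$\operatorname{Re}\chi(t)\le-c_0|t|\log(1/|t|),\qquad |t|\log(1/|t|)\ge c_0|w|^{1/2}\chi(r).$$
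Take $\vartheta=\pi-r_0$. Where (6.1) applies, $|\Theta_k|\le Cy(\kappa)|w|$. Estimate (6.2) is needed only on the outer arc, where $|\arg\zeta|\le\pi+O(r_0\log(1/r_0))$. It costs an extra factor $\exp(O(kr_0^2\log^2r_0))$, which $e^{\alpha\operatorname{Re}\chi}$ absorbs when $r_0$ is small. Off the inner arc we therefore have
$$|I|\le Cy(\kappa)\,|w|^{C-v}\exp\big(-c_0k\chi(r)|w|^{1/2}\big).\tag{6.7}$$
These parts contribute $O(y(\kappa)e^{-c_0V})$, which is negligible. ∎

## 7. Identification of $Y$ and end of the proofs

Put $H_n=b^{-d/2}(c/b)^{n-p}\,\Gamma(n-p)$.

**Lemma 12.** For each fixed integer $N\ge1$, as $n\to\infty$,
$$F_n(N)\sim\frac{K}{2b}\,\frac{(2\pi)^{d/2}}{\Gamma(bN)^d}\,H_n\,(cn)^{dbN}.$$

*Proof.* Work in the ensemble of Section 2 at $t=0$. Put $X=P_2^{1/2}$ in (M). In (T), let $X$ be the real cube root of $P_3$. Then, respectively,
$$[t^n]Z=\frac{(b/2)^n}{n!}\langle X^{2n}\rangle,\qquad [t^n]Z=\frac{(b/3)^{2n}}{(2n)!}\langle X^{6n}\rangle .$$

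To find the density of $X$, assume by symmetry that $|x_1|$ is maximal, and use $X$ as a variable in place of $x_1$. The Jacobian is bounded. For fixed $x_2,\dots,x_N$ and $|X|\to\infty$, both the Jacobian and $w_b(x_1)/w_b(X)$ tend to $1$. Concavity gives, respectively,
$$\sum x_i\ge X+\tfrac12\sum_{i\ge2}x_i,\qquad \sum x_i^2\ge X^2+\tfrac13\sum_{i\ge2}x_i^2 .$$
So dominated convergence applies, and the density of $X$ is asymptotic to $I_N|X|^{2b(N-1)}w_b(X)$. Here $I_N$ is $N$ times the ratio of the total masses for $N-1$ and $N$ variables. The Laguerre and Gaussian Selberg integrals give, respectively,
$$I_N=\frac{b^{b(2N-1)}\Gamma(b)}{\Gamma(bN)^2},\qquad I_N=\frac{b^{b(N-1)+1/2}\,\Gamma(b)}{\sqrt{2\pi}\,\Gamma(bN)} .$$

The high moments of $X$ are therefore asymptotic to Gamma integrals. In particular $[t^n]Z\sim C(c/b)^nn!\,n^{\nu}$ for some real $\nu$. For such sequences $[t^n]\log Z\sim[t^n]Z$ [Be]. By (2.1) and Stirling's formula,
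$$\text{(M): }\ F_n\sim\frac{2^{-b}\Gamma(b)}{b\sqrt\pi}\Big(\frac2b\Big)^n\Gamma\big(n+\tfrac12-b\big)\frac{(2n)^{2bN}}{\Gamma(bN)^2},$$
$$\text{(T): }\ F_n\sim\frac{6^{-b}\Gamma(b)}{2\pi}\Big(\frac6b\Big)^{n+1}\Gamma(n+1-b)\frac{(6n)^{bN}}{\Gamma(bN)} .$$
These agree with the statement, since $b^{b-1/2}=1$ for both values of $b$. ∎

**Proposition 13.** $Y(z)=K\,\Gamma^*(z)^{-d}$.

*Proof.* By Proposition 9, we may apply Proposition 11 with $y(\kappa)=1+1/\kappa$. Let $v/\log n$ range over a compact subset of $(0,\infty)$, and put $\Lambda=d\log(cn)$. The saddle equation, (6.4) and (6.5) give
$$\kappa\asymp1,\qquad r=\frac{\kappa}{ck}\Big(1+O\Big(\frac{\log k}k\Big)\Big),\qquad v=\kappa\Lambda+O(1),\qquad V\sim v,$$
and
$$\Omega\sim\Gamma(\alpha)(c/b)^\alpha r^{d/2-v}e^{\alpha\chi(r)}\sim H_n\,b^v\,\kappa^{-v}e^{\kappa\Lambda}\,(\kappa^{1/2-\kappa}e^\kappa)^d .$$
By Stirling's formula, $\kappa^{-v}e^{\kappa\Lambda}/\sqrt{2\pi v}\sim\Lambda^v/v!$. Put $E(z)=Y(z)(z^{1/2-z}e^z)^d$. Uniformly in this range,
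$$A_k(n)=H_n\frac{(b\Lambda)^v}{v!}\big(E(v/\Lambda)+o(1)\big).\tag{7.1}$$

Fix an integer $N\ge2$. In the orientable case, $\sum_kA_k(n)N^v=a_n(N)$. In the non-orientable case, the sum is $m_n(N)-a_n(N)$, and the second term is negligible by Lemma 12. In both cases the sum is asymptotic to $F_n(N)$.

The terms with $v>M\log n$ and with $v<M^{-1}\log n$ contribute at most
$$F_n(N+1)\Big(\frac N{N+1}\Big)^{M\log n}\quad\text{and}\quad F_n(N-1)\Big(\frac N{N-1}\Big)^{M^{-1}\log n}.$$
By Lemma 12, both are $o(F_n(N))$ when $M$ is large.

By (7.1), the remaining terms form a Poisson average with mean $bN\Lambda$. If $b=1$, only one parity of $v$ occurs, which gives a factor $\frac12$. Hence
$$F_n(N)=\frac1{2b}H_n\,e^{bN\Lambda}\big(E(bN)+o(1)\big).$$
Comparison with Lemma 12 gives $Y(bN)=K\,\Gamma^*(bN)^{-d}$ for all integers $N\ge2$.

The function $Y-K(\Gamma^*)^{-d}$ is bounded and holomorphic on $\operatorname{Re}z>1$, and it vanishes on an infinite arithmetic progression. These zeros violate the Blaschke condition. So the function vanishes identically. ∎

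**Proof of Theorem 1.** We now know that $Y(z)=O(\min(1,|z|)^{d/2})$ on closed subsectors, and that $Y(\kappa)\asymp\min(1,\kappa)^{d/2}$ for $\kappa>0$. Proposition 11, with this choice of $y$, gives (i).

For (ii), use the contour of the case $r_\infty=0$, now with $r=1/(cd\,k\log k)$. Define $\kappa$, $\Omega$ and $I$ from this $r$ as before. Then $\kappa\sim1/(d\log k)$. Estimates (6.6) and (6.7) remain valid, since they used only $r\to0$ and $\kappa\ge c_0/\log k$.

Locally uniformly in $w$ we have $\alpha\chi(rw)\to w$. Since $Y(z)\sim K(2\pi z)^{d/2}$ at $0$, (6.1) gives $\Theta_k(rw)\sim K(2\pi ckrw)^{d/2}$. By dominated convergence,
$$A_k(n)\sim K(2\pi ck)^{d/2}(c/b)^\alpha\Gamma(\alpha)\,r^{d-v}\cdot\frac1{2\pi i}\int e^ww^{d-v-1}\,dw .$$
The integral is over a Hankel contour, so the last factor equals $1/(v-d)!$. ∎

**Proof of Theorem 2.** On $[t_0,t_c)$ the function $\zeta$ is bounded. So (6.1) and Proposition 13 give $\Theta_k\to K$ uniformly. ∎

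**Proof of Corollary 3.** Take the non-orientable case of (M), and let $\delta=1-12t\to0$. Then $\zeta\sim\frac{8\sqrt6}5\delta^{5/4}$ and $R\sim4\sqrt6\,\delta^{1/4}$. For fixed $g\ge1$, the Bender–Canfield theorem gives
$$G_{2g}(t)\sim p_g\,\Gamma\big(\tfrac{5g-3}2\big)\,\delta^{-(5g-3)/2}.$$
Theorem 2 is uniform up to $t_c$, so we may first let $\delta\to0$ and then $g\to\infty$. Since $4\sqrt6\,K=2\sqrt3/\pi$, we obtain the stated formula for $p_g$.

Let $\mathsf v_m$ be the coefficients of the formal Riccati solution in [GM]. Carrell's theorem [Ca] states that $\mathsf v_{2g-1}=2^{g-2}\,\Gamma(\frac{5g-3}2)\,p_g$. Therefore
$$\mathsf v_m\sim\frac{\sqrt6}{2\pi}\,\Gamma(m)\Big(\frac{4\sqrt3}5\Big)^{-m}.$$
In [GM], $S'/(2\pi i)$ is defined as the constant in this formula. Hence $S'=i\sqrt6$. ∎
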